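\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\DeclareMathOperator{\supp}{supp}

\title{Unique continuation, stabilization and control\\
for von K\'arm\'an plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
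\maketitle

\begin{abstract}
We address the unique continuation problem for the dynamic von K\'arm\'an
equations: if part of a plate does not move, is the whole plate at rest?
The difficulty is that the Airy stress function is nonlocal and is not
observed. We give a positive answer for all finite-energy solutions, in
arbitrarily short time, under the multiplier condition for clamped plates
and under a geometric control condition for hinged plates. The in-plane
load is arbitrary. The transverse load may be zero, or any element of an
explicit generic class. All analytic loads are also covered, and no
restriction on the loads is needed if the observation region moves over the
whole plate.

It follows that a localized damping yields a gradient system with a compact
global attractor, and that any two states can be joined by a localized
control, also beyond the buckling threshold. For the remaining transverse
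loads we describe the only possible obstruction, and we show that it occurs
for the linearized equation.

\medskip
\noindent\textbf{Keywords:} von K\'arm\'an equations, unique continuation,
localized damping, invisible solutions.

\noindent\textbf{AMS classification:} 74K20, 35B60, 35B41, 93B05, 93D15.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main result}

\subsection{Framework}

The large deflections $u$ of a thin elastic plate $\Omega\subset\R^2$ are
described by the von K\'arm\'an equations
\begin{equation}\label{vk}
 \pa_t^2u+\Delta^2u=[F+F_0,u]+p,\qquad \Delta^2F=-[u,u],
\end{equation}
where
$[f,g]=\pa_1^2f\,\pa_2^2g+\pa_2^2f\,\pa_1^2g-2\,\pa_1\pa_2f\,\pa_1\pa_2g$.
Here $F$ is the Airy stress function, and $F_0(x)$ and $p(x)$ represent the
in-plane and transverse loads. We refer to the monograph of I.~Chueshov and
I.~Lasiecka \cite{CL}.

Suppose that friction acts in a region $\omega$ only. The plate can be
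expected to settle down only if the following unique continuation property
holds:
\begin{equation}\tag{UC}\label{UC}
 \text{every solution of \eqref{vk} with $\pa_tu=0$ in $\omega$ is an
 equilibrium.}
\end{equation}
This is a long-standing question in the theory of nonlinear plates. For a
clamped plate damped near its edge, P.~G.~Geredeli, I.~Lasiecka and
J.~T.~Webster \cite{GLW} point out that \eqref{UC} is open, and they obtain a
global attractor conditionally on it; see also \cite{CL,GW}. The obstacle is
easy to see. The equation for $\pa_tu$ contains the source $[\pa_tF,u]$, and
$\pa_tF$ depends on the motion of the whole plate. Carleman estimates would
require both $\pa_tu$ and $\pa_tF$ to vanish in $\omega$.

Several related results are known. Unloaded plates of suitable shape can be
stabilized from the boundary by multipliers \cite{Lagnese}. For other
nonlinear models, such as Berger's, see \cite{GW,ET}. M.~Bournissou,
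S.~Ervedoza and M.~Tucsnak \cite{BET} proved the local exact controllability
of von K\'arm\'an plates near \emph{real analytic} equilibria. For local,
analytic and subcritical nonlinearities $f(u)$, R.~Joly and C.~Laurent
\cite{JL13}, building on J.~Hale and G.~Raugel \cite{HR}, obtained unique
continuation by showing that undamped waves are analytic in time.
C.~Laurent and C.~Loyola extended this to finite time and to semilinear
plates \cite{LL24,LL26}. The nonlinearity in \eqref{vk} is neither local nor
subcritical.

We prove \eqref{UC} for every $F_0$, and for every $p$ outside an explicit
exceptional class. Our starting point is an argument of J.~Le~Rousseau,
G.~Lebeau, P.~Terpolilli and E.~Tr\'elat \cite{LLTT}, which simplifies one of
\cite{BLR}. To observe linear waves from an open subset $Q$ of space-time,
they use that a wave which is invisible from $Q$ remains so when it is
differentiated in $t$, whatever the shape of $Q$. A weak observability
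inequality makes the space of such waves finite dimensional. The operator
$\pa_t$ then has an eigenvector in it, and elliptic unique continuation
excludes this.

Here the invisible solutions do not form a vector space. We instead apply
the weak observability inequality to all the derivatives $\pa_t^ku$, which
are all invisible. A convergent Taylor series takes the place of the
eigenvector, and the problem again becomes elliptic. This gives the kind of
analyticity found in \cite{HR,JL13,LL24} without any compactness of the
nonlinearity.

The unobserved function $\pa_tF$ requires a different idea. In $\omega$ the
equation reduces to $[\pa_tF,u]=0$. We read this as an equation for $u$
whose coefficients are given by $\pa_tF$. Near a convex part of the edge it
is degenerate hyperbolic, and it forces one of $\pa_tF$ and $u$ to vanish on
an open set. No analyticity of the loads is needed for this.

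\subsection{Setting}\label{sec:setting}

Let $\Omega\subset\R^2$ be bounded, open and connected, with smooth boundary
and outward normal $\nu$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the
norm and inner product of $L^2=L^2(\Omega)$. The loads are real, and
\[
 F_0\in W^{2,\infty}(\Omega),\qquad p\in L^2(\Omega).
\]
The essential support $\supp p$ is regarded as a closed subset of $\Ob$.
We impose $F=\pa_\nu F=0$ on $\pa\Omega$, and the plate is either
\begin{itemize}
\item \emph{clamped}: $u=\pa_\nu u=0$ on $\pa\Omega$, and then
$V=H^2_0(\Omega)$; or
\item \emph{hinged}: $u=\Delta u=0$ on $\pa\Omega$, and then
$V=H^2(\Omega)\cap H^1_0(\Omega)$.
\end{itemize}
The norm of $V$ is $\|\Delta v\|$. Let $A=\Delta^2$ be the selfadjoint
operator defined by the form $\|\Delta v\|^2$ on $V$, so that
$D(A)\subset H^4(\Omega)$. The energy space is $\cH=V\times L^2$. For a
compact interval $I$, set
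\[
 \cX(I)=C^0(I;V)\cap C^1(I;L^2),\qquad
 \|z\|_{\cX(I)}=\sup_I\|(z,\pa_tz)\|_{\cH}.
\]

For $f,g\in H^2(\Omega)$, let $\cF(f,g)\in H^2_0(\Omega)$ solve
$\Delta^2\cF(f,g)=-[f,g]$. We use two known inequalities. The first is the
sharp regularity of the Airy function (\cite{FHLT}, \cite[Section 1.4]{CL}):
\begin{equation}\label{airy}
 \|\cF(f,g)\|_{W^{2,\infty}}\le C\|f\|_{H^2}\|g\|_{H^2}.
\end{equation}
The second (\cite[Section 1.5]{CL}) states that, for every $\eps>0$,
\begin{equation}\label{low}
 \|v\|_{H^1}^2\le\eps\big(\|\Delta v\|^2+\|\Delta\cF(v,v)\|^2\big)+C_\eps,
 \qquad v\in V.
\end{equation}
System \eqref{vk} reads
\begin{equation}\label{abs}
 \pa_t^2u+Au=N(u),\qquad N(u)=[\cF(u,u)+F_0,u]+p .
\end{equation}
By \eqref{airy}, $N$ is a continuous cubic polynomial from $V$ to $L^2$.
The energy
\[
 E=\tfrac12\|(u,\pa_tu)\|_{\cH}^2+\Pi(u),\qquad
 \Pi(u)=\tfrac14\|\Delta\cF(u,u)\|^2-\tfrac12([F_0,u],u)-(p,u),
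\]
is conserved. An integration by parts gives
$|([F_0,u],u)|\le C\|\nabla u\|^2$, so \eqref{low} yields
$E\ge\frac14\|(u,\pa_tu)\|_\cH^2-C$. Hence every datum in $\cH$ generates a
unique solution, defined on $\R$ and bounded in $\cH$. The word
\emph{solution} always refers to this class.

An \emph{equilibrium} is an $e\in D(A)$ with $Ae=N(e)$. We identify it with
$(e,0)\in\cH$. It satisfies
\begin{equation}\label{equil}
 \|\Delta e\|^2+\|\Delta\cF(e,e)\|^2=([F_0,e],e)+(p,e),
\end{equation}
so the set $\cE$ of equilibria is bounded, by \eqref{low}.

\subsection{Observation regions}

Let $\Gamma_+\subset\pa\Omega$ be the set where the curvature is positive,
with the convention that a disk has positive curvature.

\begin{definition}\label{def:adm}
A relatively open set $\omega\subset\Ob$ is \emph{admissible} in each of the
following cases.
\begin{itemize}
\item[(G1)] For some $x_0\in\R^2$, $\omega$ contains the closure of
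$\{x\in\pa\Omega\mid (x-x_0)\cdot\nu>0\}$.
\item[(G2)] The plate is hinged, no generalized geodesic has a contact of
infinite order with $\pa\Omega$, $\omega$ meets $\Gamma_+$, and $\omega$
satisfies the geometric control condition of \cite{BLR}: for some $L>0$, it
meets every generalized geodesic of length $L$.
\end{itemize}
Let $T>0$. A relatively open set $Q\subset(0,T)\times\Ob$ is
\emph{admissible} if it contains $J\times\omega$ for some admissible $\omega$
and some compact interval $J$ of positive length. We denote by $\omega_Q$
the projection of $Q$ on $\Ob$.
\end{definition}

Every neighborhood of $\pa\Omega$ is admissible. Every admissible $\omega$
meets $\Gamma_+$: under (G1), it contains the points of $\Ob$ farthest from
$x_0$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $Q$ be admissible. Assume \emph{one} of the following conditions.
\begin{itemize}
\item[\rm(L1)] $p=0$.
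\item[\rm(L2)] $\supp p$ contains a nonempty open arc of
$\Gamma_+\cap\omega_Q$.
\item[\rm(L3)] $\pa\Omega$ is contained in one connected component of
$\Ob\setminus\supp p$, and $\int_\Omega p\,\ell\,dx\ne0$ for some affine
function $\ell$.
\item[\rm(L4)] $F_0$ and $p$ are real analytic in an open subset of $\Omega$
that contains $\Omega\setminus\omega_Q$.
\end{itemize}
Then every solution of \eqref{abs} with $\pa_tu=0$ in $Q$ is an equilibrium.
\end{theorem}

For arbitrary loads we have the following alternative.

\begin{theorem}\label{alt}
Let $Q$ be admissible, and let $u$ be a solution of \eqref{abs} with
$\pa_tu=0$ in $Q$. Then $u:\R\to V$ is real analytic, and $\pa_tu=0$ in
$\R\times\omega_Q$. Moreover, either $u$ is an equilibrium, or
\begin{itemize}
\item[\rm(Z)] every nonempty open arc of $\Gamma_+\cap\omega_Q$ contains a
point that has a neighborhood in $\Ob$ on which $p$ and all the functions
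$u(t)$, $t\in\R$, vanish.
\end{itemize}
\end{theorem}

Both theorems are proven in Section~\ref{sec:proofmain}.

\begin{remark}
\begin{enumerate}
\item Conditions (L1)--(L3) do not involve $F_0$. No smallness is required
of the loads or of the solution.
\item Condition (L2) holds for every $p\in C^0(\Ob)$ that is nonzero at one
point of $\Gamma_+\cap\omega_Q$. It also holds when $\supp p=\Ob$, which
defines a dense $G_\delta$ subset of $L^2$.
\item We do not prove \eqref{UC} for all transverse loads. The loads left
out are nonzero, and vanish near a dense open subset of
$\Gamma_+\cap\omega_Q$. They are discussed in Section~\ref{sec:ex}.
\end{enumerate}
\end{remark}

\subsection{Consequences}

In Corollaries \ref{stab} and \ref{control}, $\omega$ is admissible and one
of (L1)--(L4) holds with $\omega_Q=\omega$.

\subsubsection{Stabilization}

Let $d\in L^\infty(\Omega)$ be nonnegative, with $d\ge d_0>0$ in $\omega$.
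The equation
\begin{equation}\label{damped}
 \pa_t^2u+Au+d\,\pa_tu=N(u)
\end{equation}
defines a semigroup $S(t)$ on $\cH$, and
\begin{equation}\label{diss}
 E(s)-E(t)=\int_s^t\!\!\int_\Omega d\,|\pa_tu|^2 .
\end{equation}

\begin{corollary}\label{stab}
\begin{enumerate}
\item The semigroup $S(t)$ is gradient and has a compact connected global
attractor $\mathfrak A$. The distance in $\cH$ from any trajectory to $\cE$
tends to $0$ as $t\to+\infty$. The attractor consists of complete
trajectories that also approach $\cE$ as $t\to-\infty$.
\item Assume that $p=0$ and that $F_0$ is below the buckling threshold:
$\|\Delta v\|^2-([F_0,v],v)\ge c\|\Delta v\|^2$ on $V$ for some $c>0$. Then,
for every $R>0$, there are $C,\beta>0$ such that
$E(t)\le Ce^{-\beta t}E(0)$ for $t\ge0$ whenever $E(0)\le R$.
\end{enumerate}
\end{corollary}

\subsubsection{Controllability}

\begin{corollary}\label{control}
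For every $R>0$ there is $T>0$ with the following property. For all
$y,y'\in\cH$ of norm at most $R$, there is $f\in L^2((0,T)\times\omega)$ such
that the solution of
\begin{equation}\label{controlled}
 \pa_t^2u+Au=N(u)+\mathbf 1_\omega f
\end{equation}
with $(u,\pa_tu)(0)=y$ satisfies $(u,\pa_tu)(T)=y'$.
\end{corollary}

These corollaries are proven in Sections \ref{sec:proofstab} and
\ref{sec:proofcontrol}.

\subsubsection{Moving sensors}

Condition (L4) is automatically satisfied when $\omega_Q\supset\Omega$. We
obtain the following statement.

\begin{corollary}
If $Q$ is admissible and $\omega_Q\supset\Omega$, then the conclusion of
Theorem~\ref{main} holds for all loads.
\end{corollary}

For instance, one may watch a thin strip along the edge for a short time,
and then let a small disk pass over each point of the plate. All time slices
of such a set $Q$ can be given arbitrarily small area.

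\section{Proofs}

\subsection{Proof of Theorems \ref{main} and \ref{alt}}\label{sec:proofmain}

Appendix~\ref{app} shows that, for an admissible $\omega$, there are
$C,\tau_0>0$ such that
\begin{equation}\label{res}
 |\tau|\,\|v\|\le C\Big(|\tau|^{-1/2}\|(A-\tau^2)v\|
 +|\tau|\,\|v\|_{L^2(\omega)}\Big)
\end{equation}
for $v\in D(A)$ and real $\tau$ with $|\tau|\ge\tau_0$. We first deduce a
weak observability inequality. Passing from resolvent estimates to
observability is classical \cite{BZ}. As in \cite{BET}, the decaying factor
$|\tau|^{-1/2}$ absorbs perturbations that are bounded but not compact.

\begin{lemma}\label{weak}
Let $\omega$ be admissible and let $M,T,T_0>0$. There is $C>0$ with the
following property. Let $J\subset I$ be compact intervals with
$T_0\le|J|\le|I|\le T$, let $f\in L^2(I)$, and let $z\in\cX(I)$ satisfy
\[
 \pa_t^2z+Az=h,\qquad \|h(t)\|\le M\|\Delta z(t)\|+f(t).
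\]
Then
\begin{equation}\label{wo}
 \|z\|_{\cX(I)}\le C\Big(\|\pa_tz\|_{L^2(J\times\omega)}
 +\|f\|_{L^2(I)}+\sup_I\|z\|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function supported in the interior of $J$ and equal
to $1$ on the middle half of $J$, with $C^2$ norm bounded in terms of $T_0$.
Put $y=\chi z$, and write $|\cdot|_2$ for the norm of $L^2(\R\times\Omega)$.
The energy estimate and Gronwall's lemma give
$\|z\|_{\cX(I)}\le C(\|(z,\pa_tz)(s)\|_\cH+\|f\|_{L^2})$ for every $s\in I$.
Averaging over the middle half of $J$, we get
\begin{equation}\label{w1}
 \|z\|_{\cX(I)}\le C\big(|\Delta y|_2+|\pa_ty|_2+\|f\|_{L^2}\big).
\end{equation}
The function $g=\pa_t^2y+Ay=\chi h+2\chi'\pa_tz+\chi''z$ satisfies
$|g|_2\le C(\|z\|_{\cX(I)}+\|f\|_{L^2})$.

Let $K\ge\max(\tau_0,1)$ and take the Fourier transform in $t$. We apply
\eqref{res} to $\hat y(\tau)$ for $|\tau|\ge K$, and bound $|\tau|$ by $K$
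otherwise. By Plancherel's formula,
\[
 |\pa_ty|_2\le CK^{-1/2}|g|_2+C\|\pa_ty\|_{L^2(\R\times\omega)}+K|y|_2 .
\]
Multiplying the equation for $y$ by $y$ gives
$|\Delta y|_2^2\le|\pa_ty|_2^2+K^{-1}|g|_2^2+K|y|_2^2$. We insert these two
bounds in \eqref{w1}. For $K$ large, the resulting term
$CK^{-1/2}\|z\|_{\cX(I)}$ is absorbed, and \eqref{wo} follows.
\end{proof}

The next lemma is the nonlinear counterpart of the argument of \cite{LLTT}.

\begin{lemma}\label{analytic}
Let $P(v)=q+Lv+B(v,v,v)$, where $q\in L^2$, $L:V\to L^2$ is bounded linear,
and $B:V^3\to L^2$ is bounded trilinear. Let $u\in\cX(I)$ solve
$\pa_t^2u+Au=P(u)$. Assume that $\pa_tu=0$ in $J\times\omega$, where $\omega$
is admissible and $J\subset I$ is an interval of positive length. Then $u$
extends holomorphically to a complex neighborhood of $I$, with values in the
complexification of $V$.
\end{lemma}

\begin{proof}
Write $u_k=\pa_t^ku$. We first show by induction that $u_k\in\cX(I)$ for all
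$k$. Assume this for $u_0,\dots,u_k$. Then $\pa_t^2u_k+Au_k=h_k$, where
$h_k=\pa_t^k(P(u))$ is a continuous polynomial in
$(u_0,\dots,u_k)\in V^{k+1}$. The functions $u_j$, $j<k$, are Lipschitz with
values in $V$. Hence, for small $\eta>0$, the quotient
$z=\eta^{-1}(u_k(\cdot+\eta)-u_k)$ satisfies
\[
 \|\pa_t^2z+Az\|\le M_k\|\Delta z\|+C_k,\qquad \|z\|\le\|u_k\|_{\cX(I)}
\]
on $I\cap(I-\eta)$, with constants independent of $\eta$. Moreover
$\pa_tz=0$ in $(J\cap(J-\eta))\times\omega$. By Lemma~\ref{weak},
$(z,\pa_tz)$ is bounded in $\cH$ uniformly in $t$ and $\eta$. Thus
$u_{k+1}\in L^\infty(I;V)\cap W^{1,\infty}(I;L^2)$. This function solves the
linear plate equation with source $\pa_th_k\in L^\infty(I;L^2)$, and
therefore belongs to $\cX(I)$.

We now estimate $x_k=\|u_k\|_{\cX(I)}/k!$. For $k\ge1$, Leibniz's formula
gives
\[
 \pa_t^2u_k+Au_k=DP(u)u_k+\sum_{\substack{a+b+c=k\\ a,b,c<k}}
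 \frac{k!}{a!\,b!\,c!}\,B(u_a,u_b,u_c).
\]
We apply Lemma~\ref{weak} with $M=\sup_I\|DP(u)\|_{V\to L^2}$, which does
not depend on $k$. The observation term vanishes, and
$\sup_I\|u_k\|\le\|u_{k-1}\|_{\cX(I)}$. Hence, with $C$ independent of $k$,
\[
 x_k\le C\Big(x_{k-1}+\sum_{\substack{a+b+c=k\\ a,b,c<k}}x_ax_bx_c\Big).
\]
In each term of the sum, at least two indices are nonzero. For $\rho>0$, the
numbers $s_n=\sum_{k=1}^nx_k\rho^k$, with $s_0=0$, therefore satisfy
\[
 s_n\le C\big(\rho x_0+\rho s_{n-1}+3x_0s_{n-1}^2+s_{n-1}^3\big).
\]
Choose $\delta>0$ with $C(3x_0\delta+\delta^2)\le1/2$, and then $\rho>0$
with $C\rho(x_0+\delta)\le\delta/2$. By induction $s_n\le\delta$ for all
$n$. Thus $\sup_I\|\Delta u_k\|\le\delta\rho^{-k}k!$ for $k\ge1$, which
proves the lemma.
\end{proof}

Holomorphy in time makes the problem elliptic; compare
\cite[Section 3]{LL26}. Write $t=t_1+it_2$, and let
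$\bD=\pa_{t_1}^2+\pa_{t_2}^2+\Delta$ be the Laplacian of $\R^4$. If $W$ is
holomorphic in $t$, then
\begin{equation}\label{lift}
 \bD^2W=\Delta^2W,\qquad \pa_t^2W=\pa_{t_1}^2W .
\end{equation}

\begin{lemma}\label{ucp}
Let $D\subset\C$ and $O\subset\Omega$ be open and connected. Let
$W:D\to H^4(\Omega;\C^k)$ be holomorphic, with
$|\Delta^2W|\le C(|\pa_t^2W|+|\nabla_x^2W|)$ almost everywhere in
$D\times O$. If $W$ vanishes on a nonempty open subset of $D\times O$, then
it vanishes in $D\times O$.
\end{lemma}

\begin{proof}
By \eqref{lift}, $W\in H^4_{\rm loc}(D\times O)$ satisfies
$|\bD^2W|\le C\sum_{|\alpha|\le2}|\pa^\alpha W|$. Unique continuation from
open sets for this inequality is classical \cite{Protter}. We recall why
$H^4$ regularity suffices. For a strongly pseudoconvex weight $\phi$ and
large $s$, the Carleman estimate for the Laplacian
\cite[Chapter VIII]{Hormander} reads
\[
 \sum_{|\alpha|\le2}s^{3/2-|\alpha|}\|e^{s\phi}\pa^\alpha v\|_{L^2}
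 \le C\|e^{s\phi}\bD v\|_{L^2}
\]
for $v\in H^2$ supported in a fixed compact set. Applied to $v$ and to
$\bD v$, with $v\in H^4$, it gives
$s\sum_{|\alpha|\le2}\|e^{s\phi}\pa^\alpha v\|_{L^2}
\le C\|e^{s\phi}\bD^2v\|_{L^2}$. Bounded terms of order at most two are
absorbed, and the usual cutoff argument applies.
\end{proof}

The following lemma deals with the unobserved stress function.

\begin{lemma}\label{edge}
Let $\sigma$ be a nonempty open arc of $\Gamma_+$, and let $U$ be a
relatively open neighborhood of $\sigma$ in $\Ob$. Let $G\in C^\infty(U)$
and $v\in C^2(U)$ be real functions with
\[
 [G,v]=0\ \text{ in }U,\qquad G=\pa_\nu G=v=0\ \text{ on }\sigma .
\]
If $(\pa_\nu^2G,\pa_\nu^3G)$ is not identically zero on $\sigma$, then $v$
vanishes in a neighborhood, in $\Ob$, of some point of $\sigma$.
\end{lemma}

\begin{proof}
Let $s$ be the arclength on $\sigma$, $n$ the distance to $\pa\Omega$, and
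$\kappa(s)>0$ the curvature. The Euclidean metric is $j^2ds^2+dn^2$, with
$j=1-\kappa n$. Near a suitable point of $\sigma$, which we take as $s=0$,
\[
 G=n^ma(s,n),\qquad m\in\{2,3\},\qquad a\text{ smooth},\qquad a(0,0)\ne0 .
\]
Indeed, we take $m=2$ if $\pa_\nu^2G\not\equiv0$ on $\sigma$, and $m=3$
otherwise.

In the orthonormal frame $(j^{-1}\pa_s,\pa_n)$, the Hessian of a function
$f$ has entries
\[
 H_{11}f=j^{-1}\pa_s(j^{-1}f_s)-\kappa j^{-1}f_n,\qquad
 H_{12}f=\pa_n(j^{-1}f_s),\qquad H_{22}f=f_{nn},
\]
and $[G,v]=H_{22}G\,H_{11}v+H_{11}G\,H_{22}v-2H_{12}G\,H_{12}v$. We have
\[
 H_{22}G=n^{m-2}a_1,\qquad H_{11}G=n^{m-1}a_2,\qquad H_{12}G=n^{m-1}a_3,
\]
where the $a_i$ are smooth, $a_1=m(m-1)a+O(n)$ and $a_2=-m\kappa a+O(n)$.
Dividing $[G,v]=0$ by $n^{m-2}a_2$, we obtain near the origin
\begin{equation}\label{epd}
 nv_{nn}+\beta v_n-cv_{ss}+nb\,v_{sn}+q\,v_s=0 .
\end{equation}
The coefficients are smooth, and
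\[
 \beta=m-1+O(n),\qquad c=\frac{m-1}{\kappa}+O(n)>0 .
\]
Equation \eqref{epd} is hyperbolic for $n>0$, and we use $n$ as the evolution
variable. Put
\[
 \mathsf e=\tfrac12(nv_n^2+cv_s^2),\qquad
 \mathsf f=-cv_sv_n+\tfrac12nb\,v_n^2 .
\]
Multiplying \eqref{epd} by $v_n$ gives
\[
 \pa_n\mathsf e+\pa_s\mathsf f
 =-\big(\beta-\tfrac12-\tfrac12nb_s\big)v_n^2-(c_s+q)v_sv_n
 +\tfrac12c_nv_s^2 .
\]
Since $m\ge2$, we have $\beta-\frac12-\frac12nb_s\ge\frac14$ for small $n$.
Hence there are $\delta,C>0$ such that, for $|s|\le\delta$ and
$0<n\le\delta$,
\[
 \pa_n\mathsf e+\pa_s\mathsf f\le C\,\mathsf e,\qquad
 |\mathsf f|\le Cn^{-1/2}\,\mathsf e .
\]
For small $n$, let $\mathsf E(n)$ be the integral of $\mathsf e(\cdot,n)$
over $|s|\le\delta-2C\sqrt n$. The endpoints move inward at speed
$Cn^{-1/2}$, so their contribution to $\mathsf E'$ dominates the flux
$\mathsf f$. Thus $\mathsf E'\le C\mathsf E$ for $n>0$. The function
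$\mathsf E$ is continuous at $0$, and $\mathsf E(0)=0$ because $v_s=0$ on
$\sigma$. Therefore $\mathsf E=0$. It follows that $\nabla v=0$, and then
$v=0$, near the origin.
\end{proof}

We combine these lemmas in a statement on the linearized equation, which is
also needed for the corollaries.

\begin{proposition}\label{core}
Let $Q\subset(0,T)\times\Ob$ be admissible, and let $u$ be a solution of
\eqref{abs} with $\pa_tu=0$ in $Q$. Let $w:[0,T]\to V$ be real analytic, with
\begin{equation}\label{lin}
 \pa_t^2w+Aw=DN(u)w,\qquad w=0\ \text{ in }Q .
\end{equation}
If $w\not\equiv0$, then {\rm(Z)} holds and none of {\rm(L1)--(L4)} holds.
\end{proposition}

\begin{proof}
\emph{Step 1: extension to complex time.}
Lemma~\ref{analytic} applies to $u$ on every compact interval containing
$[0,T]$, so $u$ is analytic on $\R$. Let $D\subset\C$ be a convex open
neighborhood of $[0,T]$, small enough that $u$ and $w$ are holomorphic near
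$\overline D$. Each point of $\omega_Q$ has a neighborhood in which $\pa_tu$
and $w$ vanish during some time interval. By analytic continuation,
\begin{equation}\label{spread}
 \pa_tu=0\ \text{ in }\R\times\omega_Q,\qquad
 w=0\ \text{ in }D\times\omega_Q .
\end{equation}
Put $F=\cF(u,u)$ and $G=2\cF(u,w)$, where $\cF$ is extended by complex
bilinearity. Equations \eqref{abs} and \eqref{lin} persist in $D$, and the
latter gives
\begin{equation}\label{sys}
 \Delta^2w=-\pa_t^2w+[F+F_0,w]+[G,u],\qquad \Delta^2G=-2[u,w].
\end{equation}
By \eqref{airy}, $Au$ and $Aw$ are holomorphic with values in $L^2$. So $u$
and $w$ are holomorphic with values in $H^4(\Omega)\subset C^2(\Ob)$. By
elliptic regularity, the same holds for $F$ and $G$. In particular,
$\nabla^2u$ and $\nabla^2(F+F_0)$ are bounded on $D\times\Omega$.

Lemma~\ref{ucp} thus applies to $W=(w,G)$. In view of \eqref{spread} and
$w\not\equiv0$, it shows that
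\begin{equation}\label{Gnonzero}
 \begin{gathered}
 \text{there is no nonempty open subset of $\omega_Q\cap\Omega$}\\
 \text{on which $G(t)$ vanishes for all $t\in[0,T]$.}
 \end{gathered}
\end{equation}

\emph{Step 2: proof of {\rm(Z)}.}
By \eqref{spread} and \eqref{sys}, for $t\in[0,T]$,
\[
 \Delta^2G(t)=0,\qquad [G(t),u(t)]=0\qquad\text{in }\omega_Q .
\]
Since $G(t)\in H^2_0(\Omega)$, it is smooth in $\omega_Q$ up to the boundary.
Let $\sigma$ be a nonempty open arc of $\Gamma_+\cap\omega_Q$.

Suppose that $\pa_\nu^2G(t)=\pa_\nu^3G(t)=0$ on $\sigma$ for all
$t\in[0,T]$. The extension of $G(t)$ by zero is then biharmonic in a fixed
small disk centered on $\sigma$. Being analytic, it vanishes in this disk,
which contradicts \eqref{Gnonzero}.

Hence Lemma~\ref{edge} applies to $G(t)$ and $u(t)$ for some $t$, and $u(t)$
vanishes near a point of $\sigma$. By \eqref{spread}, it does so for all
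$t\in\R$, in a fixed neighborhood. Equation \eqref{vk} gives $p=0$ there.
This proves (Z), and (Z) excludes (L2).

\emph{Step 3: exclusion of {\rm(L1)} and {\rm(L3)}.}
As $\Gamma_+\cap\omega_Q\neq\emptyset$, property (Z) provides a boundary
point near which $u$ and $p$ vanish. Let $O$ be the component of
$\Omega\setminus\supp p$ adjacent to this point. In $D\times O$ we have
$\Delta^2u=-\pa_t^2u+[F+F_0,u]$. By Lemma~\ref{ucp} and analyticity in time,
$u=0$ in $\R\times O$.

Under (L1), $O=\Omega$. Then $u=0$ and $G=0$, which contradicts
\eqref{Gnonzero}.

Under (L3), $u(t)$ is supported in a fixed compact subset of $\Omega$. For
$S\in W^{2,\infty}$ we have, in the sense of distributions,
\[
 [S,u]=\pa_2^2(u\,\pa_1^2S)+\pa_1^2(u\,\pa_2^2S)
 -2\pa_1\pa_2(u\,\pa_1\pa_2S).
\]
Testing \eqref{vk} against the affine function $\ell$ therefore gives
$\frac{d^2}{dt^2}\int u\,\ell\,dx=\int p\,\ell\,dx\ne0$ on $\R$. This is
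impossible, because $u$ is bounded in $L^2$.

\emph{Step 4: exclusion of {\rm(L4)}.}
Assume that the loads are analytic in an open set
$O\supset\Omega\setminus\omega_Q$. Suppose that $u,F,w,G$ are holomorphic
with values in $H^k_{\rm loc}(O)$, for some $k\ge4$. Since
$H^{k-2}_{\rm loc}$ is an algebra, \eqref{vk} and \eqref{sys} show that
their bilaplacians are holomorphic with values in $H^{k-2}_{\rm loc}(O)$.
Interior elliptic estimates then allow us to replace $k$ by $k+2$. The four
functions are thus smooth in $D\times O$.

By \eqref{lift}, their real and imaginary parts solve a semilinear system
with principal part $\bD^2\,\mathrm{Id}$. The remaining terms are
polynomials in derivatives of order at most two, with analytic coefficients.
Smooth solutions of analytic elliptic systems are analytic
\cite{Friedman,Morrey}. Hence $w(t)$ is real analytic in $O$.

Fix $t\in[0,T]$, and let $Z$ be the interior of the zero set of $w(t)$ in
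$\Omega$. It contains $\omega_Q\cap\Omega$. A boundary point of $Z$ in
$\Omega$ would lie in $O$, and would then belong to $Z$ by analyticity. As
$\Omega$ is connected, $Z=\Omega$. Thus $w\equiv0$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorems \ref{main} and \ref{alt}]
By Lemma~\ref{analytic}, $u$ is analytic on $\R$, and so $\pa_tu=0$ in
$\R\times\omega_Q$. The function $w=\pa_tu$ satisfies \eqref{lin}. If $u$ is
not an equilibrium, then $w\not\equiv0$ on $[0,T]$. By
Proposition~\ref{core}, (Z) then holds and (L1)--(L4) all fail.
\end{proof}

\subsection{Proof of Corollary \ref{stab}}\label{sec:proofstab}

We begin with a remark on weak limits. Let $v_n\rightharpoonup v$ in $V$.
Then $\nabla v_n\to\nabla v$ in $L^4$, and the identity
\[
 [v,v]=2\pa_1\pa_2(\pa_1v\,\pa_2v)-\pa_1^2\big((\pa_2v)^2\big)
 -\pa_2^2\big((\pa_1v)^2\big)
\]
gives $\cF(v_n,v_n)\to\cF(v,v)$ in $H^2_0$. Consequently
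$\Pi(v_n)\to\Pi(v)$ and, by \eqref{airy}, $N(v_n)\rightharpoonup N(v)$ in
$L^2$.

Now consider solutions $u_n$ of \eqref{damped} that are bounded in $\cX(I)$.
By Ascoli's theorem, along a subsequence, $u_n\to u$ in $C^0(I;L^2)$ and
$(u_n,\pa_tu_n)(t)\rightharpoonup(u,\pa_tu)(t)$ in $\cH$ for every $t$. By
the remark, $u$ is again a solution.

\medskip
\emph{First statement.}
If $E$ is constant along a trajectory, then $d\,\pa_tu=0$ by \eqref{diss},
and $u$ is an equilibrium by Theorem~\ref{main}. So $E$ is a strict Lyapunov
function. The set $\cE$ is bounded, and so are the orbits of bounded sets.
By the standard theorem on gradient systems (\cite[Section 3.8]{Hale},
\cite[Section 7.5]{CL}), all the assertions follow once $S(t)$ is shown to
be asymptotically compact. We use the energy method of J.~Ball \cite{Ball}.

Let $(y_n)$ be bounded in $\cH$, let $t_n\to+\infty$, and put
$(u_n,\pa_tu_n)(t)=S(t_n+t)y_n$. After extraction, $u_n$ converges in the
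above sense, on every compact interval, to a solution $u$ defined on $\R$.
We may also assume that the energies of the $u_n$, which are bounded and
monotone in $t$, converge pointwise. Put $z_n=u_n-u$. By the weak continuity
of $\Pi$,
\[
 \delta(t):=\lim_nE(u_n)(t)-E(u)(t)
 =\tfrac12\lim_n\|(z_n,\pa_tz_n)(t)\|_\cH^2 .
\]
By \eqref{diss} and weak convergence, for $s<t$,
\[
 \delta(s)-\delta(t)=\lim_n\int_s^t\!\!\int_\Omega d\,|\pa_tz_n|^2 .
\]
Thus $\delta$ is nonnegative, bounded and nonincreasing.

Since $N$ is Lipschitz on bounded sets, Lemma~\ref{weak} applies to $z_n$ on
$[s,s+1]$, with $f=\|d\,\pa_tz_n\|$ and with $M$ independent of $s$ and $n$.
It yields $\delta(s)\le C(\delta(s)-\delta(s+1))$. The right-hand side tends
to $0$ as $s\to-\infty$, so $\delta\equiv0$. In particular $S(t_n)y_n$
converges strongly.

\medskip
\emph{Second statement.}
Here $\cE=\{0\}$ by \eqref{equil}, and $E$ is comparable to
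$\|(u,\pa_tu)\|_\cH^2$ on the invariant set $\{E\le R\}$. By \eqref{diss},
it suffices to prove that
$\|(u,\pa_tu)(0)\|_\cH^2\le C\int_0^1\!\int_\Omega d\,|\pa_tu|^2$ on this
set.

If this fails, there are solutions $u_n$, with bounded norms
$\alpha_n=\|(u_n,\pa_tu_n)(0)\|_\cH>0$, such that $v_n=u_n/\alpha_n$
satisfies $\int_0^1\!\int_\Omega d\,|\pa_tv_n|^2\to0$. The sequence $(v_n)$
is bounded in $\cX([0,1])$. After extraction, $\alpha_n\to\alpha$ and
$v_n\to v$ in $C^0([0,1];L^2)$, where
\[
 \pa_t^2v+Av=[\alpha^2\cF(v,v)+F_0,v],\qquad
 \pa_tv=0\ \text{ in }(0,1)\times\omega .
\]
Lemma~\ref{weak} applied to $v_n$ shows that $v\not\equiv0$.

If $\alpha>0$, then $\alpha v$ is an equilibrium by Theorem~\ref{main}, so
$v=0$. If $\alpha=0$, then $v$ is analytic by Lemma~\ref{analytic}.
Proposition~\ref{core}, with $u=0$ and $w=\pa_tv$, gives $\pa_tv=0$. Then
$Av=[F_0,v]$, and again $v=0$. Both cases are contradictory.\qed

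\subsection{Proof of Corollary \ref{control}}\label{sec:proofcontrol}

\emph{Step 1: controllability near an equilibrium $e$.}
The operator $DN(e):V\to L^2$ is bounded and symmetric. Hence $H=A-DN(e)$ is
selfadjoint and bounded below, with form domain $V$. We claim that the
solutions of $\pa_t^2\varphi+H\varphi=0$ satisfy
\begin{equation}\label{obs}
 \|(\varphi,\pa_t\varphi)(0)\|_{L^2\times V'}
 \le C\|\varphi\|_{L^2((0,1)\times\omega)} .
\end{equation}
Fix $\mu>0$ such that $H+\mu:V\to V'$ is invertible, and set
\[
 z(t)=-(H+\mu)^{-1}\pa_t\varphi(0)+\int_0^t\varphi(s)\,ds .
\]
Then $\pa_t^2z+Hz=-\mu z(0)$ and $z\in\cX([0,1])$. The norm of $z$ in this
space is comparable to the left-hand side of \eqref{obs}.

If \eqref{obs} fails, there is a sequence of such functions with
$\|z_n\|_{\cX([0,1])}=1$ and $\pa_tz_n\to0$ in $L^2((0,1)\times\omega)$. A
subsequence converges in $C^0([0,1];L^2)$ to a solution $z$ of
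$\pa_t^2z+Hz=-\mu z(0)$ with $\pa_tz=0$ in $(0,1)\times\omega$. By
Lemma~\ref{weak}, $z\not\equiv0$. By Lemma~\ref{analytic}, $z$ is analytic.
Proposition~\ref{core}, with $u=e$ and $w=\pa_tz$, gives $\pa_tz=0$. Thus
$(H+\mu)z=0$ and $z=0$, a contradiction.

By duality \cite{Lions}, \eqref{obs} means that the linearization of
\eqref{controlled} at $e$ is exactly controllable in $\cH$ in time $1$. The
state at time $1$ is a $C^1$ function of the initial state and of the
control. The implicit function theorem then provides an open ball
$B_e\subset\cH$, centered at $e$, any two points of which can be joined in
time $1$.

\medskip
\emph{Step 2: global controllability.}
We travel along the attractor, as in \cite{JL14}. Write $y\leadsto y'$ if
some control steers $y$ to $y'$. By time reversal,
$(u^0,u^1)\leadsto(v^0,v^1)$ implies $(v^0,-v^1)\leadsto(u^0,-u^1)$. In
particular, the relation $\leadsto$ is symmetric on $\cE$. For $e\in\cE$, let
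\[
 O_e=\{y\in\cH\mid e\leadsto y\text{ and }y\leadsto e\}.
\]
Two such sets are equal or disjoint. Each is open, by Step 1 and by the
continuity of the forward and backward flows for a fixed control.

The solutions of \eqref{damped} with $d=\mathbf 1_\omega$ are controlled
trajectories. Let $\mathfrak A$ be the corresponding attractor and let
$y\in\mathfrak A$. Since $\cE$ is compact, the complete trajectory through
$y$ meets some $B_e$ in the past and some $B_{e'}$ in the future. Hence
$e\leadsto y\leadsto e'$. By symmetry $e'\leadsto e$, and so $y\in O_e$. As
$\mathfrak A$ is connected, it lies in a single set $O_{e_0}$.

Each point of $\mathfrak A$ has a neighborhood that can be steered to $e_0$
in a fixed time, and one can wait at $e_0$. By compactness, a neighborhood
of $\mathfrak A$ can be steered to $e_0$ in a fixed time. The damped flow
sends the ball of radius $R$ into this neighborhood in a time that depends
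only on $R$. This steers $y$ to $e_0$, and time reversal steers $e_0$ to
$y'$.\qed

\section{Some examples and a counter-example}\label{sec:ex}

\subsection{Damping along the edge}

Let $\omega$ be an arbitrarily thin neighborhood of $\pa\Omega$, as in
\cite{GLW}. Whatever the in-plane load, Theorem~\ref{main} applies to
\begin{itemize}
\item a plate without transverse load, possibly buckled, by (L1);
\item a plate under its own weight, or under any pressure that is almost
everywhere nonzero, by (L2);
\item a simply connected plate under a compactly supported load with nonzero
resultant force or moment, by (L3). This includes all nonzero compactly
supported loads of constant sign.
\end{itemize}

\subsection{An invisible mode on the disk}

Proposition~\ref{core} says that, under (L1)--(L4), the linearized equation
has no invisible solution. Some restriction on the loads is necessary for
this.

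\begin{proposition}\label{counter}
Let $\Omega$ be the unit disk. For every small $\eps>0$, there are loads
$F_0,p\in C^\infty(\Ob)$, an equilibrium $e$ with $A-DN(e)$ positive
definite, and an eigenfunction $\varphi$ of $A-DN(e)$ supported in the
annulus $\{\,||x|-\frac12|\le\eps\,\}$.
\end{proposition}

If $\lambda$ is the eigenvalue, then $\cos(\sqrt\lambda\,t)\varphi$ solves
the linearized equation. It is unaffected by any damping placed outside the
annulus.

\begin{proof}
For functions of $r=|x|$ we have $[f,g]=(f'g')'/r$ and
$\Delta^2f=(r(\Delta f)')'/r$. Fix a real $\psi\in C_c^\infty(-1,1)$ with
$\frac32\int\psi'^2=1$. Write $r=\frac12+\eps\xi$, and set
\[
 \Phi(r)=\psi(\xi),\qquad \varphi=\Phi'/r,\qquad \lambda=\eps^{-5},\qquad
 q=r(\Delta\varphi)'-\lambda\Phi .
\]
We look for a function $\gamma$, positive for $|r-\frac12|\le\eps$, such that
\begin{equation}\label{ode}
 -r(\gamma'+\gamma/r)'=2q\varphi'/\gamma,\qquad \gamma(0)=\gamma(1)=0 .
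\end{equation}
The right-hand side is understood to be zero for $|r-\frac12|>\eps$.

The Green function of the left-hand side is
$K(r,\tilde r)=\frac12r_-(r_+^{-1}-r_+)$, where $r_-=\min(r,\tilde r)$ and
$r_+=\max(r,\tilde r)$. Note that $K(\frac12,\frac12)=\frac38$. We have
$q=-\eps^{-5}(\psi+O(\eps))$ and $\varphi'=2\eps^{-2}(\psi''+O(\eps))$. With
$\gamma(r)=\eps^{-3}g(\xi)$, the integral form of \eqref{ode} on the annulus
is
\[
 g(\xi)=\int_{-1}^1\frac{k_\eps(\xi,\eta)}{g(\eta)}\,d\eta ,
\]
where $k_\eps$ is continuous and converges uniformly to
$k_0(\eta)=-\frac32\psi(\eta)\psi''(\eta)$ as $\eps\to0$.

Since $\int k_0=1$, the function $g=1$ solves the limit equation. The
linearization at this solution is $h\mapsto h+\int k_0h$, which is
invertible on $C^0([-1,1])$. The implicit function theorem gives a positive
solution for small $\eps$. The Green formula extends $\gamma$ to a solution
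of \eqref{ode} on $[0,1]$. This solution is smooth, and proportional to $r$
near $0$.

Define the smooth radial functions
\[
 e(r)=-\int_r^1\frac{q}{\gamma},\qquad G(r)=-\int_r^1\gamma .
\]
Then $e$ vanishes near $\pa\Omega$, and $G\in H^2_0(\Omega)$. Differentiating
\eqref{ode} and the identity $q=G'e'$, we find
\[
 \Delta^2G=-2[e,\varphi],\qquad \Delta^2\varphi-\lambda\varphi=[G,e].
\]
Choose $F_0=-\cF(e,e)$ and $p=\Delta^2e$. Then $e$ is an equilibrium and
$DN(e)v=2[\cF(e,v),e]$. Hence $(A-DN(e))\varphi=\lambda\varphi$. Finally, the
quadratic form of $A-DN(e)$ is $\|\Delta v\|^2+2\|\Delta\cF(e,v)\|^2$.
\end{proof}

\subsection{An open question}

Proposition~\ref{counter} concerns the linearized equation only. We do not
know whether the nonlinear equation \eqref{abs} has, for some exceptional
load, a nonstationary solution that is invisible from an admissible region.
By Theorem~\ref{alt}, such a solution would have exactly zero deflection, at
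all times, near a dense open subset of the observed strictly convex part of
the edge.

\appendix
\section{The resolvent estimate}\label{app}

We prove \eqref{res} by standard arguments. We may assume that $\tau\ge1$.
Set $g=(A-\tau^2)v$.

\paragraph{Hinged plates.}
The Dirichlet wave equation is observable from $\omega$ in some time $T$.
This is proven in \cite{Lions} under (G1), and in \cite{BLR,LLTT} under
(G2). Together with Duhamel's formula, it gives
\[
 \|\nabla U(0)\|+\|\pa_tU(0)\|\le C\Big(
 \|\pa_tU\|_{L^2((0,T)\times\omega)}
 +\|(\pa_t^2-\Delta)U\|_{L^1(0,T;L^2)}\Big)
\]
for finite-energy functions $U$ that vanish on $\pa\Omega$. Taking
$U=e^{i\sqrt\tau\,t}v$, we get
\[
 \|v\|\le C\big(\|v\|_{L^2(\omega)}+\tau^{-1/2}\|(-\Delta-\tau)v\|\big).
\]
If $\Delta_D$ is the Dirichlet Laplacian, then
$A-\tau^2=(-\Delta_D+\tau)(-\Delta_D-\tau)$. Hence
$\|(-\Delta-\tau)v\|\le\tau^{-1}\|g\|$, and \eqref{res} follows.

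\paragraph{Clamped plates.}
We may take $v$ real. By (G1), there is $\theta\in C^\infty(\Ob;[0,1])$ that
vanishes at the boundary points where $(x-x_0)\cdot\nu>0$, and such that
$\supp(1-\theta)\subset\omega$. The field $m=\theta(x)(x-x_0)$ satisfies
$m\cdot\nu\le0$ on $\pa\Omega$.

Put $\mathcal M=m\cdot\nabla+\frac12\operatorname{div}m$. Then
$(v,\mathcal Mv)=0$. On $\pa\Omega$ we have $\mathcal Mv=0$ and
$\pa_\nu\mathcal Mv=(m\cdot\nu)\Delta v$. Green's formula gives
\[
 (g,\mathcal Mv)=\big(\Delta v,(\Delta\mathcal M-\mathcal M\Delta)v\big)
 -\frac12\int_{\pa\Omega}(m\cdot\nu)|\Delta v|^2 .
\]
The operator $\Delta\mathcal M-\mathcal M\Delta-2\Delta$ has order two and is
supported in $\supp(1-\theta)$. Let $\chi\in C^\infty(\Ob;[0,1])$ be
supported in $\omega$ and equal to $1$ near $\supp(1-\theta)$. Using the sign
of $m\cdot\nu$, we obtain
\[
 \|\Delta v\|^2\le C\big(\|g\|\,\|v\|_{H^1}+\|\chi v\|_{H^2}^2\big)
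 \le C\big(\|g\|\,\|v\|_{H^1}+\|\chi\Delta v\|^2+\|v\|_{H^1}^2\big).
\]
Testing the equation against $\chi^2v$ and against $v$ gives
\begin{align*}
 \|\chi\Delta v\|^2&\le\tau^2\|v\|_{L^2(\omega)}^2+\|g\|\,\|v\|
 +C\|\Delta v\|\,\|v\|_{H^1},\\
 \tau^2\|v\|^2&\le\|\Delta v\|^2+\|g\|\,\|v\| .
\end{align*}
Set $X=\|\Delta v\|+\tau\|v\|$ and
$Y=\tau^{-1/2}\|g\|+\tau\|v\|_{L^2(\omega)}$. By interpolation,
$\|v\|_{H^1}\le C\tau^{-1/2}X$. The three inequalities then yield
$X^2\le C(XY+Y^2+\tau^{-1/2}X^2)$. For large $\tau$ this gives $X\le CY$,
which implies \eqref{res}.

\end{document}
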